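\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,mathptmx}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
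\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\sloppy

\title[Connectivity of Cremona groups]{Connectivity of Cremona groups and cancellation for birational correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Families of birational self-maps of a variety $X$ form a presheaf of groups $\Bir(X)$, introduced by Demazure~\cite{Dem}. We study its singular complex, in analogy with the singular complex of framed correspondences in~\cite{AGP}. For $n\geq 3$ the singular complex of the Cremona group $\Cr_n=\Bir(\PP^n)$ over an infinite field is shown to be $(n-2)$-connected. The same holds for the topological groups $\Cr_n(\RR)$ and $\Cr_n(\CC)$, and the stable Cremona group is contractible. We also prove a Cancellation Theorem: if $X$ is not uniruled and has positive dimension, then
$$C_*\Bir(X)\to C_*\Bir(X\times\A^n),\quad n\geq 1,$$
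is a weak equivalence on reduced affine schemes.

All these statements are reduced to a Deformation Theorem for families of birational maps over possibly singular bases.
\end{abstract}

\maketitle
\thispagestyle{empty}\pagestyle{plain}

\section{Introduction}

In Voevodsky's approach to motivic homotopy theory, a presheaf $F$ of correspondences is turned into a homotopy type by passing to the singular complex
$$C_*F(T)=F(\Delta^\bullet\times T).$$
A basic question is how this homotopy type changes when the source and the target of the correspondences are multiplied by the same variety. Cancellation theorems answer it for the pointed variety $(\mathbb G_m,1)$. They are known for finite correspondences~\cite{V}, for framed correspondences~\cite{AGP} and for finite flat correspondences~\cite{Ba}. The framed case underlies the description of motivic infinite loop spaces in~\cite{GP,EHKSY}.

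This paper treats the corresponding question for birational correspondences, that is, for graphs of birational maps. The birational self-maps of a variety $X$ form a presheaf of groups $\Bir(X)$, whose definition is recalled in Section~\ref{prelim}. The principal example is the \emph{Cremona group}
$$\Cr_n=\Bir(\A^n)=\Bir(\PP^n).$$
The maps $f\mapsto f\times\id_{\A^1}$ define the \emph{stable Cremona group} $\Cr_\infty=\colim_n\Cr_n$.

The study of the homotopy type of $\Cr_n$ began with Serre's question~\cite{Se} whether $\Cr_n$ is connected. Blanc~\cite{Bl} answered it in the affirmative over algebraically closed fields. Blanc and Furter~\cite{BF} showed that $\Cr_n$ is not an ind-variety for $n\geq 2$, and constructed a Euclidean topology which makes $\Cr_n(\RR)$ and $\Cr_n(\CC)$ topological groups. Blanc and Zimmermann~\cite{BZ} proved that for $n\geq 2$ these two groups are path connected, and that over an infinite field any two elements of $\Cr_n$ are joined by an affine line. These results compute $\pi_0$. We know of no earlier computation of the higher homotopy groups for $n\geq 2$.

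Our main result is the following

\begin{theorema}[Connectivity]
Let $k$ be an infinite field and let $T$ be an affine $k$-scheme of finite type.
\begin{enumerate}
\item If $n\geq 3$, then
$$\pi_m(C_*\Cr_n(T))=1\quad\text{for }\ 0\leq m\leq n-2-\dim T.$$
In particular, the simplicial group $\Cr_n(\Delta^\bullet_k)$ is $(n-2)$-connected.
\item For every $n\geq 1$ the homomorphism $C_*\Cr_n(T)\to C_*\Cr_{n+1}(T)$ factors through a contractible simplicial group. Hence $C_*\Cr_\infty(T)$ is contractible.
\end{enumerate}
\end{theorema}

The topological counterpart of Theorem~A is the following

\begin{theoremb}
Let $K$ be $\RR$ or $\CC$, and give $\Cr_n(K)$ the Euclidean topology.
\begin{enumerate}
\item For $n\geq 3$ the group $\Cr_n(K)$ is $(n-2)$-connected.
\item For $n\geq 1$ the map $\Cr_n(K)\to\Cr_{n+1}(K)$ is trivial on all homotopy groups.
\item For $n\geq 2$ the group $\Cr_n(\CC)$ is simply connected.
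\end{enumerate}
\end{theoremb}

By obstruction theory, for $n\geq 3$ every principal $\Cr_n(K)$-bundle over a CW complex of dimension less than $n$ is therefore trivial. For example, every $\CC\PP^n$-bundle with structure group $PGL_{n+1}(\CC)$ over such a complex has a continuous fibrewise birational trivialization, whatever its Brauer class.

Thus multiplication by $\A^1$ kills all homotopy groups when the variety is rational. For varieties which are not uniruled it preserves them.

\begin{theoremc}[Cancellation]
Let $k$ be an infinite field and let $X$ be a smooth geometrically integral $k$-scheme of positive dimension which is not geometrically uniruled. Then for every $n\geq 1$ and every reduced affine $k$-scheme $T$ of finite type the map
$$-\times\id_{\A^n}\colon C_*\Bir(X)(T)\to C_*\Bir(X\times\A^n)(T)$$
is a weak equivalence.
\end{theoremc}

We deduce these theorems from a statement about individual families. Write $J(X,n)\subset\Bir(X\times\A^n)$ for the subgroup of maps commuting with the projection to $X$. Write $f\sim g$ if $f$ and $g$ are joined by a homotopy parametrized by $\A^1$.

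\begin{theoremd}[Deformation]
Let $k$ be an infinite field and let $T$ be a $k$-scheme of finite type.
\begin{enumerate}
\item Suppose that $T$ is affine and that $X$ is smooth, geometrically integral and of positive dimension. Then $f\sim 1$ in $J(X,n)$ for all $n\geq 1$ and all $f\in J(X,n)(T)$.
\item Suppose that $n\geq 3$ and $\dim T\leq n-2$, and let $f\in\Cr_n(T)$. Then $f_{T'}\sim 1$ for every morphism $T'\to T$ with $T'$ affine of finite type.
\end{enumerate}
\end{theoremd}

For the second part we restrict $f$ to a monomial curve of large degree. We move the resulting family of curves back to a line by null-homotopic transformations, and then deform $f$ to its normal derivative along that line. The gain from using a line instead of a point is that the derivative is a matrix of rational functions, and such matrices can always be contracted.

Each step has a precedent. Deformation to the derivative at a fixed point is the Alexander trick; it is applied to Cremona groups in~\cite{BZ}. The contraction of matrices is an elementary instance of the contractibility of spaces of rational maps~\cite{Ga}. That a single subvariety of large enough codimension can be straightened is known from~\cite{Je} in the affine setting and from~\cite{MP} in the birational one. High powers of a coordinate provide general position here, as they do in~\cite{V,AGP}. The new point is to straighten curves in a family along which their degree drops. This is done in Sections~\ref{projections} and~\ref{sectionD}, and it is the source of the bound $n-2$.

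We do not know whether this bound is sharp, nor whether $\Cr_n$ is contractible for some fixed $n\geq 2$. The paper takes its question from the theory of framed motives, but it proves no new statement about framed motives themselves.

The following conventions are in force below:
\begin{itemize}
\item $k$ is an infinite field, and schemes are separated and of finite type over $k$;
\item a \emph{variety} is a smooth geometrically integral scheme;
\item $Y_T$ stands for $Y\times T$, regarded as a scheme over $T$;
\item $\Delta^m$ is the algebraic $m$-simplex, and $\partial\Delta^m$ is the union of its faces.
\end{itemize}

\section{Preliminaries}\label{prelim}

This section fixes the definitions and explains how homotopy groups are read off from families over singular schemes.

Let $Y$ be a variety and $T$ a scheme. An open subset $U\subset Y_T$ is \emph{$T$-dense} if it meets every fibre of $Y_T\to T$. Such subsets are stable under base change and finite intersections. They are schematically dense by~\cite[11.10.10]{EGA}. Hence two morphisms from an open subset of $Y_T$ to a separated scheme are equal as soon as they agree on a $T$-dense open subset.

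A function $g\in\cO(Y_T)$ is \emph{primitive} if it is nonzero on every fibre, that is, if $D(g)$ is $T$-dense. We put
$$\cR(Y_T)=\colim_U\cO(U),$$
where $U$ runs over the $T$-dense open subsets.

\begin{definition}[Demazure~\cite{Dem}]
An element of $\Bir(Y)(T)$ is a $T$-isomorphism $f\colon U\to U'$ between $T$-dense open subsets of $Y_T$. Two such isomorphisms are identified if they agree on a $T$-dense open subset. Composition and base change make $\Bir(Y)$ a presheaf of groups.
\end{definition}

The presheaves $\Bir(X)$ and $J(X,n)$ do not change if $X$ is replaced by a nonempty open subset. So we may always assume that $X$ is affine.

\begin{definition}
Let $G$ be a presheaf of groups and let $f,g\in G(T)$. We write $f\sim g$ if there is $h\in G(T\times\A^1)$ with $h_0=f$ and $h_1=g$. The coordinate on this affine line is denoted by $\lambda$.
\end{definition}

Homotopies can be multiplied and inverted. Therefore the elements $f\sim 1$ form a normal subgroup of $G(T)$, and $\sim$ is congruence modulo this subgroup.

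For $a\in\cR(X_T)^n$ let $\tau_a\in J(X,n)(T)$ be the \emph{shear}
$$\tau_a(x,y)=(x,y+a(x)).$$
If $a$ is regular on $V\subset X_T$, then $\tau_a$ is an automorphism of $V\times\A^n$. The homotopy $\tau_{\lambda a}$ shows that $\tau_a\sim 1$.

\begin{lemma}\label{spheres}
Let $G$ be $\Bir(Y)$ or $J(X,n)$, and let $m\geq 0$. If $f\sim 1$ for every $f\in G(\partial\Delta^{m+1}\times T)$, then $\pi_m(C_*G(T))=1$.
\end{lemma}

\begin{proof}
In the second case put $Y=X\times\A^n$. A class in $\pi_m$ of the simplicial group $C_*G(T)$ is represented by an element $g\in G(\Delta^m\times T)$ all of whose faces are $1$.

Write $S=\partial\Delta^{m+1}\times T$ as $S_0\cup S_1$, where $S_0=\Delta^m\times T$ comes from the zeroth face and $S_1$ comes from the union of the other faces. Then $S$ is the pushout of $S_0$ and $S_1$ along the closed subscheme $S_{01}=\partial\Delta^m\times T$. Represent $g$ by an isomorphism $U\to U'$ over $S_0$. It is the identity over each face of $\Delta^m$, hence over $S_{01}$. In particular, $U$ and $U'$ have the same restriction to $S_{01}$. Put
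$$\widetilde U=Y_S\setminus(Y_{S_0}\setminus U),\qquad \widetilde U'=Y_S\setminus(Y_{S_0}\setminus U').$$
These open subsets are $S$-dense and coincide over $S_1$. Gluing $g$ with the identity over $S_1$, we obtain an isomorphism $\widetilde U\to\widetilde U'$, and so an element $f\in G(S)$.

The element $f$ defines a map of simplicial sets $\partial\Delta[m+1]\to C_*G(T)$ which represents the class of $g$. Every $q$-simplex of $\partial\Delta[m+1]\times\Delta[1]$ determines an affine linear morphism $\Delta^q\to\partial\Delta^{m+1}\times\A^1$. Pulling back a homotopy $f\sim 1$ along these morphisms gives a simplicial homotopy from our map to the constant one. Hence the class of $g$ is trivial.
\end{proof}

\section{Theorem A, Theorem B and Theorem C}

In this section Theorem~D is taken for granted. Its proof occupies Sections~\ref{useful}--\ref{sectionD}. By Lemma~\ref{spheres}, its first part has the following consequence.

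\begin{corollary}\label{Jcontractible}
If $\dim X>0$ and $T$ is affine, then $C_*J(X,n)(T)$ is contractible.
\end{corollary}

\begin{proof}[Proof of Theorem~A]
(1). The scheme $\partial\Delta^{m+1}\times T$ is affine of dimension $m+\dim T\leq n-2$. So the assertion follows from Theorem~D(2) and Lemma~\ref{spheres}.

(2). The map $f\times\id_{\A^1}$ preserves the last coordinate. Hence the homomorphism factors through $C_*J(\A^1,n)(T)$, which is contractible by Corollary~\ref{Jcontractible}. Homotopy groups commute with filtered colimits, so $C_*\Cr_\infty(T)$ is contractible too.
\end{proof}

\begin{proof}[Proof of Theorem~B]
We take $k=K$. By Lemma~\ref{continuous}, a family $f\in\Cr_n(T)$ induces a continuous map $T(K)\to\Cr_n(K)$. In particular, homotopic families induce homotopic maps.

Let $a\colon S^m\to\Cr_n(K)$ be continuous. By Lemma~\ref{lifting} we may assume that $a$ is a composite
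$$S^m\xrightarrow{a'}T(K)\xrightarrow{f}\Cr_n(K),$$
where $T$ is quasi-affine of dimension at most $m$ and $f\in\Cr_n(T)$. By Jouanolou's lemma~\cite[1.5]{Jo} there is a torsor $T'\to T$ under a vector bundle such that $T'$ is affine. The map $T'(K)\to T(K)$ is a fibre bundle with contractible fibres, so $a'$ lifts to $T'(K)$.

(1). If $n\geq 3$ and $m\leq n-2$, then $f_{T'}\sim 1$ by Theorem~D(2). Hence $a$ is homotopic to the constant map.

(2). For arbitrary $m$ we have $f_{T'}\times\id_{\A^1}\sim 1$ by Theorem~D(1).

(3). It remains to treat $n=2$. The group $\Cr_2(\CC)$ is path connected by~\cite{BZ}. Let $m=1$ and represent $f$ by $U\to U'$. By Lemma~\ref{lifting} the image of $a'$ lies in a semialgebraic set $Q$ of real dimension at most one. The union of the sets $\CC^2\setminus U_b(\CC)$, $b\in Q$, has real dimension at most three. Choose a point $p$ outside it, and replace $T$ by the open subscheme over which $p$ lies in $U$. This subscheme contains $Q$.

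After composing with two translations, $f$ fixes the origin. Lemma~\ref{linearization}, with $X$ a point, shows that $a$ is homotopic to a loop in $GL_2(\CC)$. Such a loop is homotopic to a power of the loop $\diag(z,1)$, $|z|=1$. The family $\diag(z,1)$ over $\mathbb G_m$ preserves the second coordinate, so it is null-homotopic by Theorem~D(1).
\end{proof}

\begin{proof}[Proof of Theorem~C]
We may assume that $X$ is affine. We claim that for every reduced affine scheme $S$ the map
\begin{equation}\label{product}
J(X,n)(S)\times\Bir(X)(S)\to\Bir(X\times\A^n)(S),\qquad (j,g)\mapsto j\circ(g\times\id),
\end{equation}
is bijective. Injectivity is clear.

Let $f\colon U\to U'$ represent an element of the target, and let $p$ be the projection to $X_S$. By Corollary~\ref{sections}(2) there is a section $\gamma$ of $p$ such that $\gamma^{-1}(U)$ is $S$-dense. Put $g=p\circ f\circ\gamma$.

Let $b$ be a geometric point of $S$. The map $p\circ f_b$ is dominant. It is constant on the lines parallel to each coordinate axis of $\A^n$, for otherwise $X_b$ would be uniruled~\cite[IV.1.3]{Ko}. Hence $p\circ f_b=g_b\circ p$. Since $S$ is reduced, it follows that $p\circ f=g\circ p$.

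In the same way we find $g'$ with $p\circ f^{-1}=g'\circ p$. The maps $g$ and $g'$ are dominant on all fibres and inverse to each other. So $g\in\Bir(X)(S)$ and $f\circ(g\times\id)^{-1}\in J(X,n)(S)$, which proves the claim.

Now take $S=\Delta^q\times T$ for all $q$. The bijections~\eqref{product} identify the map of the theorem with the inclusion of the second factor into $C_*J(X,n)(T)\times C_*\Bir(X)(T)$. It is a weak equivalence by Corollary~\ref{Jcontractible}.
\end{proof}

\section{Useful lemmas}\label{useful}

Here we collect the properties of primitive functions that are needed later. In this section $T$ is an affine scheme, $X$ is an affine variety of positive dimension, and $w\in\cO(X)$ is a nonconstant function.

\begin{lemma}\label{kronecker}
Let $G\in\cO(X_T)[y_1,\dots,y_n]$ be a primitive function on $(X\times\A^n)_T$. Then for all large $N$ the function
$$G(w^N,w^{N^2},\dots,w^{N^n})\in\cO(X_T)$$
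is primitive.
\end{lemma}

\begin{proof}
The coefficients of $G$ lie in $M\otimes_k\cO(T)$ for a finite-dimensional subspace $M\subset\cO(X)$. Since $w$ is transcendental over $k$, there is a discrete valuation $v$ of $k(X)$, trivial on $k$, with $v(w)\neq 0$. Elements with distinct values are linearly independent over $k$, so $v$ takes finitely many values on $M\setminus 0$.

Let $N$ exceed all differences of these values and the degree of $G$ in $y$. Then the sum of the subspaces $w^{jN}M$, $j\geq 0$, is direct, and it stays direct after any extension of $k$. The substitution sends distinct monomials of $G$ to distinct powers $w^{jN}$. So on each fibre the result can vanish only if all coefficients of $G$ vanish there.
\end{proof}

\begin{corollary}\label{sections}
\begin{enumerate}
\item Every $T$-dense open subset of $X_T$ contains $D(g)$ for a primitive function $g$. Hence $\cR(X_T)$ is the localization of $\cO(X_T)$ at the primitive functions, and its units are the quotients of primitive functions.
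\item For every $T$-dense open subset $U\subset(X\times\A^n)_T$ there is $a\in\cO(X)^n$ such that the preimage of $U$ under the section $x\mapsto(x,a(x))$ is $T$-dense.
\end{enumerate}
\end{corollary}

\begin{proof}
(1). If the open subset is $D(g_1)\cup\dots\cup D(g_r)$, apply Lemma~\ref{kronecker} to $g_1y_1+\dots+g_ry_r$. The resulting primitive function lies in the ideal $(g_1,\dots,g_r)$.

(2). By (1), applied to $X\times\A^n$, the set $U$ contains $D(G)$ with $G$ primitive. Take $a=(w^N,\dots,w^{N^n})$ with $N$ large.
\end{proof}

A matrix $A\in GL_n(\cR(X_T))$ defines the element $(x,y)\mapsto(x,A(x)y)$ of $J(X,n)(T)$. We denote it by the same letter.

\begin{lemma}\label{matrices}
One has $A\sim 1$ in $J(X,n)$ for every $A\in GL_n(\cR(X_T))$.
\end{lemma}

\begin{proof}
Write the first column of $A$ as $(a_1/g,\dots,a_n/g)$ with $g$ primitive. There is no fibre on which all $a_i$ vanish. Lemma~\ref{kronecker}, applied to $a_1+a_2y_1+\dots+a_ny_{n-1}$, shows that elementary row operations make the upper left entry a unit. By induction on $n$, the matrix $A$ is a product of elementary matrices and a diagonal matrix. An elementary matrix is contracted by multiplying its off-diagonal entry by $\lambda$.

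By Corollary~\ref{sections}(1) it remains to join a primitive function $g$ to $1$ through primitive functions. The polynomial $(1-\lambda)g+\lambda y$ is primitive over $T\times\A^1$. Hence so is $(1-\lambda)g+\lambda w^N$ for all large $N$, and this function joins $g$ to $w^N$. The same formula joins $1$ to $w^N$.
\end{proof}

\section{Homotopies for maps fixing a section}

The next lemma deforms a map to its normal derivative. In it $X$ is any variety, possibly a point, and $T$ is any scheme. We identify $X_T$ with the zero section of $(X\times\A^n)_T$.

\begin{lemma}\label{linearization}
Let $f\colon U\to U'$ represent an element of $\Bir(X\times\A^n)(T)$. Suppose that $U$ contains a $T$-dense open subset of $X_T$ on which $f$ is the identity. Then $f\sim A$ for some $A\in GL_n(\cR(X_T))$. If $f$ lies in $J(X,n)$, then so does the homotopy.
\end{lemma}

\begin{proof}
By schematic density, $f$ is the identity on $U\cap X_T$ and $f^{-1}$ is the identity on $U'\cap X_T$. So these two sets coincide; call them $V$. Write $f=(f',f'')$, with $f'$ taking values in $X$ and $f''$ in $\A^n$. Consider
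$$\mu\colon(X\times\A^n)_{T\times\A^1}\to(X\times\A^n)_T,\qquad \mu(x,y,\lambda)=(x,\lambda y).$$
The open subsets $\mu^{-1}(U)$ and $\mu^{-1}(U')$ are $(T\times\A^1)$-dense, since at $\lambda=0$ both equal $V\times\A^n$.

The components of $f''\circ\mu$ vanish on the subscheme $\lambda=0$, and $\lambda$ is not a zero divisor. Therefore
$$h(x,y,\lambda)=\bigl(f'(x,\lambda y),\ \lambda^{-1}f''(x,\lambda y),\ \lambda\bigr)$$
is a well defined morphism on $\mu^{-1}(U)$. It takes values in $\mu^{-1}(U')$, because $\mu\circ h=f\circ\mu$. The same construction for $f^{-1}$ gives a morphism in the opposite direction. The two are mutually inverse where $\lambda$ is invertible, hence everywhere.

Thus $h\in\Bir(X\times\A^n)(T\times\A^1)$. We have $h_1=f$ and $h_0(x,y)=(x,A(x)y)$, where $A(x)=(\partial f''/\partial y)(x,0)$. The matrix $A$ is invertible because $h_0$ is an automorphism of $V\times\A^n$. If $f'$ is the projection to $X$, then $h$ lies in $J(X,n)$.
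\end{proof}

\begin{proposition}\label{partone}
Let $T$ be affine and $\dim X>0$. Then $f\sim 1$ in $J(X,n)$ for every $f\in J(X,n)(T)$.
\end{proposition}

\begin{proof}
Assume that $X$ is affine and represent $f$ by $U\to U'$. Choose $a$ as in Corollary~\ref{sections}(2). On a $T$-dense open subset of $X_T$ we then have $f(x,a(x))=(x,a'(x))$ with $a'$ regular. The element $\tau_{a'}^{-1}\circ f\circ\tau_a$ satisfies the hypothesis of Lemma~\ref{linearization}, so it is null-homotopic by Lemma~\ref{matrices}. Since shears are null-homotopic, so is $f$.
\end{proof}

\section{Projections of families of curves}\label{projections}

In this section we project a family of rational curves from $\PP^n$ to $\PP^{n-1}$ so that it remains immersed at the generic points of all fibres. It is not enough that each curve be projected birationally. Where the degree drops, the closure of the family acquires extra components, and their projections must be kept away from those generic points.

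\begin{proposition}\label{projection}
Let $n\geq 3$ and $\dim T\leq n-2$. Let $V\subset\A^1_T$ be a $T$-dense open subset and let $\phi\colon V\to\PP^n_T$ be a locally closed immersion over $T$. Suppose that no geometric fibre $\phi(V_b)$ lies in a plane. Then there are a point $c\in\PP^n(k)$ lying on none of these curves and an open subset $W\subset\PP^{n-1}_T$ with the following property. If $\pi$ is the projection from $c$ and $\psi=\pi\circ\phi$, then $\psi^{-1}(W)$ is $T$-dense and
$$\psi\colon\psi^{-1}(W)\to W$$
is a closed immersion.
\end{proposition}

\begin{proof}
Let $Z\subset\PP^n_T$ be the closure of $\phi(V)$, with the reduced structure, and put $E=Z\setminus\phi(V)$. Then $E$ is closed and nowhere dense in $Z$, so
$$\dim Z\leq\dim T+1,\qquad\dim E\leq\dim T.$$
Since $k$ is infinite, the open subsets $T_a=\{b\in T\mid (a,b)\in V\}$, $a\in k$, cover $T$. Choose a finite subcover. The corresponding constant sections form a subscheme $S\subset V$ which is quasi-finite and surjective over $T$.

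We define four subsets of $\PP^n$. Below $b$ runs over the geometric points of $T$ and $s$ runs over $S_b$.
\begin{enumerate}
\item $B_1$ is the image of $Z$.
\item $B_2$ is the union of the lines joining $\phi(s)$ to the points of $E_b$.
\item $B_3$ is the union of the tangent lines to $\phi(V_b)$ at the points $\phi(s)$.
\item $B_4$ is the union of the sets $\Sigma(C_b)$ of Appendix~\ref{segre}, where $C_b$ is the closure of $\phi(V_b)$.
\end{enumerate}

Each of them is constructible of dimension at most $\dim T+1\leq n-1$. For $B_1$ this is clear. The sets $B_2$ and $B_3$ are images of $\PP^1$-bundles over $S\times_TE$ and over $S$, and both of these schemes have dimension at most $\dim T$. The set $B_4$ is the image of the set of pairs $(b,c)$ with $c\in\Sigma(C_b)$. This set of pairs is constructible by Chevalley's theorems on images and on fibre dimensions. Its fibres over $T$ have dimension at most one by Lemma~\ref{segrelemma}.

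As $k$ is infinite, we can choose $c\in\PP^n(k)$ outside the four sets. Since $c\notin B_1$, the morphism $\pi\colon Z\to\PP^{n-1}_T$ is finite. Put
$$W_0=\PP^{n-1}_T\setminus\pi(E),\qquad V_0=\psi^{-1}(W_0).$$
The reduction of $V_0$ is the preimage of $W_0$ in $Z$. Hence $\psi\colon V_0\to W_0$ is proper and quasi-finite, and so it is finite. Let $\mathcal Q$ be the cokernel of $\cO_{W_0}\to\psi_*\cO_{V_0}$, and let $W\subset W_0$ be the complement of its support. Then $\psi^{-1}(W)\to W$ is a closed immersion.

It remains to check that $\psi^{-1}(W)$ meets each geometric fibre $V_b$. Pick $s\in S_b$. We have $s\in V_0$, because $c\notin B_2$. The map $\psi_b$ is unramified at $s$, because $c\notin B_3$. It is injective outside a finite set, because $c\notin B_4$. So the finite morphism $\psi_b\colon(V_0)_b\to(W_0)_b$ has nonempty source and is birational onto its image. The formation of $\mathcal Q$ and of its support commutes with base change. Therefore the generic point of that image lies in $W$.
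\end{proof}

We shall also have to extend a function from the projected curves to the ambient space.

\begin{lemma}\label{extension}
Let $T$ be affine, let $V\subset\A^1_T$ be a $T$-dense open subset, and let $\psi=(\psi_1,\dots,\psi_r)$ be a closed $T$-immersion of $V$ into an open subset $W\subset\A^r_T$. Suppose that $\psi_1$ is nonconstant on every geometric fibre. Then there is a primitive function $g$ on $\A^r_T$ such that $V'=\psi^{-1}(D(g))$ is $T$-dense and
$$\psi^*\colon\cO(D(g))\to\cO(V')$$
is surjective.
\end{lemma}

\begin{proof}
Write $W=D(g_1)\cup\dots\cup D(g_l)$. By Corollary~\ref{sections}(1), each $g_j\circ\psi$ is a quotient of two polynomials in the coordinate $t$ of $\A^1$, with primitive denominator. Let $D$ bound the degrees of all these polynomials. Take $N>2D$ and put
$$g=\sum_{j=1}^l x_1^{jN}g_j.$$

Fix a geometric fibre and a pole of $\psi_1$ on its projective completion. On this fibre some $g_j\circ\psi$ is nonzero, and each nonzero one has order between $-D$ and $D$ at the pole. So the nonzero summands of $g\circ\psi$ have pairwise distinct orders there, and $g\circ\psi\neq 0$ on the fibre. Thus $V'$ is $T$-dense and $g$ is primitive. Since $D(g)\subset W$, the morphism $V'\to D(g)$ is a closed immersion into an affine scheme.
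\end{proof}

\section{Theorem D}\label{sectionD}

One more lemma is needed. For $N\geq 2$ let $\gamma_N\colon\A^1\to\A^n$ be the closed immersion
$$\gamma_N(t)=(t^{N^{n-1}},\dots,t^N,t).$$

\begin{lemma}\label{curve}
Let $f\colon U\to U'$ represent an element of $\Cr_n(T)$. For all large $N$ the open subset $V=\gamma_N^{-1}(U)$ of $\A^1_T$ is $T$-dense, and no geometric fibre of $f(\gamma_N(V))$ lies in a hyperplane.
\end{lemma}

\begin{proof}
Passing to a finite open cover, we may assume that $T$ is affine. By Corollary~\ref{sections}(1) we can write $f=(a_1/a_0,\dots,a_n/a_0)$, where the $a_i$ are polynomials, $a_0$ is primitive and $D(a_0)\subset U$. On each geometric fibre $f$ is dominant, so $a_0,\dots,a_n$ are linearly independent there.

Let $N$ exceed the degrees of all $a_i$. Over any field, composition with $\gamma_N$ is injective on polynomials of degree less than $N$. Hence $a_0\circ\gamma_N,\dots,a_n\circ\gamma_N$ are linearly independent on each geometric fibre. This gives both assertions.
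\end{proof}

\begin{proof}[Proof of Theorem~D]
Part (1) is Proposition~\ref{partone}. To prove part (2), represent $f$ by $U\to U'$ and choose $\gamma=\gamma_N$ and $V$ as in Lemma~\ref{curve}. The morphism $f\circ\gamma\colon V\to\PP^n_T$ is a locally closed immersion. Since $n\geq 3$, it satisfies the hypotheses of Proposition~\ref{projection}. Let $c$ and $W$ be as in that proposition.

\smallskip
\emph{Step 1: moving the centre of projection to infinity.} Choose $\alpha\in PGL_{n+1}(k)$ which takes $c$ to the point at infinity of the $x_n$-axis. We have $\alpha\sim 1$ in $\Cr_n$. Indeed, $\alpha$ is a product of elementary matrices and of maps multiplying one affine coordinate by a constant. The former are contracted inside $PGL_{n+1}$. Each of the latter preserves a coordinate, so it is null-homotopic by part (1).

In the new coordinates, projection from $c$ is the map $(x_1,\dots,x_n)\mapsto(x_1,\dots,x_{n-1})$, and the preimage of $\A^{n-1}$ under it is $\A^n$. Replace $W$ by $W\cap\A^{n-1}_T$ and $V$ by the preimage of this set. Then $V$ is still $T$-dense, because no fibre of our family of curves lies in a hyperplane. Write
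$$\alpha\circ f\circ\gamma=(\phi_1,\dots,\phi_n)\colon V\to\A^n_T.$$
The morphism $\psi=(\phi_1,\dots,\phi_{n-1})\colon V\to W$ is a closed immersion, and $\phi_1$ is nonconstant on every geometric fibre.

These properties are preserved by base change, and the dimension of $T$ will not be used again. So we replace $T$ by $T'$ and assume from now on that $T$ is affine.

\smallskip
\emph{Step 2: straightening the curves.} Apply Lemma~\ref{extension} to $\psi$. It provides $g$, $V'$ and a function $\rho\in\cO(D(g))$ such that
$$\rho(\psi(t))=t-\phi_n(t)\quad\text{on }V'.$$
Write a point of $\A^n$ as $(z,x_n)$ with $z\in\A^{n-1}$, and write $\gamma(t)=(\gamma'(t),t)$. Consider the three shears
\begin{align*}
\sigma(z,x_n)&=(z+\gamma'(x_n),\ x_n),\\
\beta(z,x_n)&=(z,\ x_n+\rho(z)),\\
\beta'(z,x_n)&=(z-\psi(x_n),\ x_n).
\end{align*}
They are automorphisms of $\A^n_T$, of $D(g)\times\A^1$ and of $\A^{n-1}\times V$ respectively, and all of them are null-homotopic. Put
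$$F=\beta'\circ\beta\circ\alpha\circ f\circ\sigma.$$
Then $F\sim f$. On $0\times V'$ the factors of $F$ act by
$$(0,t)\longmapsto\gamma(t)\longmapsto(\psi(t),\phi_n(t))\longmapsto(\psi(t),t)\longmapsto(0,t),$$
where the second arrow is $\alpha\circ f$. At each stage the map applied is an open immersion on a neighbourhood of the curve. So $F$ is an open immersion on a neighbourhood of $0\times V'$, and it is the identity on $0\times V'$.

\smallskip
\emph{Step 3: passing to the normal derivative.} Regard $\A^n$ as $X\times\A^{n-1}$, where $X$ is the $x_n$-axis. By Lemma~\ref{linearization} we have $F\sim A$ for some $A\in GL_{n-1}(\cR(X_T))$, and $A\sim 1$ by Lemma~\ref{matrices}. Hence $f\sim 1$, and Theorem~D follows.
\end{proof}

\appendix

\section{Some facts on the Euclidean topology}

Let $K$ be $\RR$ or $\CC$. Consider the $(n+1)$-tuples of forms of degree $d$ in $n+1$ variables which define birational self-maps of $\PP^n$; common factors are allowed. Taken up to a scalar, they form a locally closed subset $H_d$ of a projective space~\cite[Section~2]{BF}. Let $\widehat H_d$ be the cone over $H_d$, without the vertex and with the reduced structure.

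The set $\Cr_n(K)_{\leq d}$ of maps of degree at most $d$ is given the quotient topology from $H_d(K)$. The Euclidean topology on $\Cr_n(K)$ is the colimit of these topologies. We use the following results of~\cite[Section~5]{BF}:
\begin{itemize}
\item the space $\Cr_n(K)_{\leq d}$ is locally compact and Hausdorff, and the surjection $H_d(K)\to\Cr_n(K)_{\leq d}$ is proper;
\item the inclusions $\Cr_n(K)_{\leq d}\subset\Cr_n(K)_{\leq d+1}$ are closed embeddings;
\item every compact subset of $\Cr_n(K)$ lies in some $\Cr_n(K)_{\leq d}$.
\end{itemize}
Being a proper image of a second countable space, $\Cr_n(K)_{\leq d}$ is second countable, hence separable and metrizable.

\begin{lemma}\label{continuous}
For every $K$-scheme $T$ and every $f\in\Cr_n(T)$, the induced map $T(K)\to\Cr_n(K)$ is continuous.
\end{lemma}

\begin{proof}
We may assume that $T$ is affine. Write $f=(a_1/a_0,\dots,a_n/a_0)$ with $a_0$ primitive, and homogenize the $a_i$ to a common degree $d$. This gives a continuous lift $T(K)\to H_d(K)$.
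\end{proof}

\begin{lemma}\label{lifting}
Every continuous map $a\colon S^m\to\Cr_n(K)$ is freely homotopic to a composite
$$S^m\xrightarrow{a'}T(K)\xrightarrow{f}\Cr_n(K),$$
where $T$ is a quasi-affine $K$-scheme of dimension at most $m$, $f\in\Cr_n(T)$, and the image of $a'$ lies in a semialgebraic set of real dimension at most $m$.
\end{lemma}

\begin{proof}
The case $m=0$ is clear, so let $m\geq 1$. Choose $d$ such that $a$ takes values in $Y=\Cr_n(K)_{\leq d}$. For $D\geq d$ let $P\subset\widehat H_D(K)$ be the set of tuples of norm one which define an element of $Y$. It is a locally compact semialgebraic set, and in particular it is locally contractible. The map $P\to Y$ is proper and surjective. Its fibre over a map of degree $e$ is homeomorphic to the unit sphere in the space of forms of degree $D-e$. Take $D$ so large that all these spheres have dimension greater than $m$.

Smale's Vietoris theorem~\cite{Sm} applies to a proper surjection between path connected, locally compact, separable metric spaces. It says in particular that the map is surjective on $\pi_m$ if the source is locally contractible and the fibres are locally contractible and $(m-1)$-connected. The fibres of $P\to Y$ are connected, so the finitely many components of $P$ correspond to those of $Y$, and the theorem applies to each of them. Hence $a$ lifts up to homotopy to a map $a'\colon S^m\to P$.

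Using a semialgebraic triangulation of $P$, we may assume that the image of $a'$ lies in a semialgebraic set $Q$ of real dimension at most $m$. Let $T$ be the Zariski closure of $Q$ in $\widehat H_D$. Then $\dim T\leq m$. For $K=\RR$ this is standard. For $K=\CC$, regard $Q\subset\CC^r$ as a subset of $\RR^{2r}\subset\CC^{2r}$. Its Zariski closure in $\CC^{2r}$ has dimension at most $m$, and the image of this closure under $(u,v)\mapsto u+iv$ contains $Q$.

It remains to see that the tautological tuple $(a_0,\dots,a_n)$ defines an element $f\in\Cr_n(T)$. Let $U\subset\A^n_T$ be the open subset on which $a_0$ and the Jacobian of $(a_1/a_0,\dots,a_n/a_0)$ are invertible. It is $T$-dense, and the morphism $U\to\A^n_T$ is \'etale. On each geometric fibre this morphism is also birational, hence an open immersion by Zariski's Main Theorem. So it is \'etale and universally injective, and therefore an open immersion.
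\end{proof}

\section{Centres of non-injective projection}\label{segre}

Let $C\subset\PP^n$ be an integral projective curve over an algebraically closed field. Denote by $\Sigma(C)$ the set of points $c\notin C$ such that, for infinitely many $x\in C$, the line through $c$ and $x$ contains another point of $C$. This set is constructible. If $c\in\Sigma(C)$, then the condition holds for all but finitely many $x$. If $c\notin C\cup\Sigma(C)$, then projection from $c$ is injective on $C$ outside a finite set.

The following fact belongs to the classical theory of the Segre locus (see~\cite{CC}). We include a proof which is valid in every characteristic.

\begin{lemma}\label{segrelemma}
If $C$ does not lie in a plane, then $\dim\Sigma(C)\leq 1$.
\end{lemma}

\begin{proof}
For $x\in C$ let $K_x$ be the closure of the union of the lines joining $x$ to the other points of $C$. It is an irreducible surface containing $C$, and it is a cone with vertex $x$.

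Suppose that $\Sigma(C)$ contains an irreducible locally closed surface $\Sigma_0$. Consider the pairs $(c,x)\in\Sigma_0\times C$ for which the line through $c$ and $x$ contains another point of $C$. They form a constructible set whose fibres over $\Sigma_0$ are cofinite in $C$. This set is therefore dense, and for all but finitely many $x$ its fibre over $x$ is dense in $\Sigma_0$. For such $x$ we get $K_x=\overline\Sigma_0$.

Thus $\overline\Sigma_0$ is a cone with two distinct vertices $x$ and $x'$. Choose $z\in\overline\Sigma_0$ off the line through them. The line through $x$ and $z$ lies in $\overline\Sigma_0$, and so do all lines joining its points to $x'$. Hence $\overline\Sigma_0$ is a plane. This plane contains $C$, a contradiction.
\end{proof}

\end{document}
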